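\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\begin{document}

\title{Proof of the Decay Laws for Annihilating Charged Particles
with Long-Range Interactions in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove decay laws for the reaction $A_++A_-\to\emptyset$ in one dimension,
with a force $r^{-n}$ and random initial positions, directly from the
many-particle Langevin equation. For every $n>1/2$ the density is determined
up to constant factors, with or without diffusion, except at one crossover
point, where our bounds differ by a logarithm. This decides between
conflicting scaling theories. The logarithmic correction predicted at $n=1$ is
absent, and without diffusion a law $(t\log t)^{-1/5}$ holds at $n=2$.
For $0<n<1/2$, annihilation becomes instantaneous in the large-system limit.
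\end{abstract}
\maketitle

The reaction $A+B\to\emptyset$ is the standard example of kinetics controlled
by fluctuations. A random local excess of one species can disappear only by
transport, and the density decays as
\begin{equation}
\rho\propto t^{-\nu},
\end{equation}
with $\nu=\min(d/4,1)$ for freely diffusing particles in $d$
dimensions~\cite{OZ}. Bramson and Lebowitz proved this law up to constant
factors~\cite{BL}.

For charges interacting through a force $r^{-n}$, the decay laws have rested on
simulations and on approximations that disagree with each other. A
self-consistent closure~\cite{GRC} and the scaling model of Burlatsky, Ginzburg
and Clark~\cite{BGC} give $\nu=d/(2n+2-d)$ for $d-1\le n\le1+d/2$. Ispolatov
and Krapivsky~\cite{IK}, for noiseless motion in $d=1$, obtained this exponent
only for $1/2<n<1$. They predicted $(t\log t)^{-1/3}$ at $n=1$, $\nu=1/(n+2)$
for $n>1$, and size-dependent kinetics for $n\le1/2$. Rutenberg~\cite{R}
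assumed a scaling form for the domain profiles. His currents give, for the same
noiseless problem, $\nu=1/(2n+1)$ up to $n=2$ and $\nu=1/(n+3)$ beyond. His
method leaves logarithms undetermined, although he also expected them at $n=d$.

Rigorous work on such systems has concerned well-posedness and continuum
limits, on the line without noise~\cite{vM} and in the plane with
noise~\cite{vM2}. On the line, the integrated charge is known to obey a
comparison principle~\cite{BKM,vM}, and we build on that idea. To our
knowledge, none of the predicted exponents has been proved for the interacting
particles.

In this Letter we settle the question for $d=1$. Place $\Lambda/2$ charges of
each sign independently and uniformly on a ring of length $\Lambda$. They have
unit mobility and diffusion constant $D\ge0$, and opposite charges annihilate
on contact. The force has magnitude $F(r)=\int_r^\infty K$, where $K$ is any
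even continuous function with
\begin{equation}
K(r)\asymp(1+|r|)^{-n-1}.
\end{equation}
Thus $F$ is a power law with a bounded core. The symbol $\asymp$ means that the
ratio lies between two positive constants. These constants, and all those
denoted $c$ or $C$, are independent of $t$ and $\Lambda$. Let $N(t)$ be the
number of survivors and $\rho(t)=\av{N(t)}/\Lambda$.

{\bf Theorem.} {\it For all $t\ge2$ and $\Lambda\ge CL(t)$, the following laws
hold.

If $1/2<n<3/2$, or if $D=0$ and $1/2<n<2$ (long-range region),
\begin{equation}
\rho\asymp t^{-1/(2n+1)},\qquad L=t^{2/(2n+1)};\label{long}
\end{equation}
if $D>0$ and $n>3/2$ (diffusive region),
\begin{equation}
\rho\asymp t^{-1/4},\qquad L=t^{1/2};\label{diff}
\end{equation}
if $D=0$ and $n>2$ (pressure region),
\begin{equation}
\rho\asymp t^{-1/(n+3)},\qquad L=t^{2/(n+3)};\label{press}
\end{equation}
and if $D=0$ and $n=2$ (marginal point),
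\begin{equation}
\rho\asymp(t\log t)^{-1/5},\qquad L=(t\log t)^{2/5}.\label{marg}
\end{equation}
At $D>0$, $n=3/2$, with $L=t^{1/2}$, we have
$ct^{-1/4}\le\rho\le Ct^{-1/4}\log t$. Finally, if $0<n<1/2$, then
$\rho(t)\to0$ as $\Lambda\to\infty$ for every fixed $t>0$.}

No segregation or scaling hypothesis is used. The lower bounds follow from an
estimate of how much charge can cross a point. The upper bounds must also
exclude long-lived mixtures of the two species. This cannot be done for every
configuration, since at $D=0$ an equally spaced alternating chain is an
equilibrium. We show that mixtures amplify a small relative shift of the two
species, whereas the mean effect of this shift is conserved.

We begin with the Langevin equation. Unroll the ring and label the survivors in
order, so that $x_i\le x_{i+1}$ and $x_{i+N}=x_i+\Lambda$. With charges
$q_i=\pm1$ and time variable $s$,
\begin{align}
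dx_i&=q_iE_i\,ds+\sqrt{2D}\,dW_i+d\xi_{i-1}-d\xi_i,\label{sde}\\
E_i&=\sum_{j<i}q_jF(x_i-x_j)-\sum_{j>i}q_jF(x_j-x_i).
\end{align}
The sums converge by neutrality. The Brownian motions $W_i$ of one period are
independent. The process $\xi_i$ increases only when like charges $i$ and $i+1$
touch; this reflection relabels identical particles that would otherwise cross.
Stochastic equations with Lipschitz coefficients and normal reflection in a
convex domain have unique strong solutions~\cite{T}. This defines the motion
until opposite neighbors touch. We then remove touching opposite neighbors
until none remain, and restart. Below, the first index of any sum runs over one
period, and a second index runs over the whole line.

Let $h(x,s)$ be the periodic integer-valued height that jumps by $q_i$ at
$x_i$, has $h(0,0)=0$, and changes at a point only when a particle passes. A
particle has {\it level} $k$ if it joins the heights $k-1$ and $k$; we then
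write $h_i=k-\frac12$. Its level never changes. The particles of level $k$ are
the endpoints of $S_k=\{h\ge k\}$, so their charges alternate. Summation by
parts gives
\begin{equation}
E_i=\int K(y-x_i)\,[h_i-h(y)]\,dy.\label{field}
\end{equation}

The initial height satisfies
\begin{equation}
\Pr\Big(\sup_{|x|\le r}|h(x,0)|>a\sqrt r\Big)\le Ce^{-a},\qquad r\ge1.
\label{init}
\end{equation}
Indeed, by periodicity we may take $r\le\Lambda/2$. The process
$h(x,0)/(1-x/\Lambda)$ is a martingale in $x\in[0,r]$, and independence gives
$\av{\cosh\theta h(r,0)}\le e^{r(\cosh\theta-1)}$. Doob's inequality with
$\theta=2/\sqrt r$ yields (\ref{init}).

Assume for now that $n>1/2$, and fix $\gamma$ with $1/2<\gamma<\min(n,1)$.
Define $\sigma(m)=m$, $m\log(em)$ or $m^{n-1}$ for $n<2$, $n=2$ or $n>2$,
respectively. In every case of the theorem, $L=L(t)$ satisfies
\begin{equation}
t\,\big[DL^{-2}+\sigma(\sqrt L)L^{-n-1}\big]\asymp1.\label{scale}
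\end{equation}

{\bf Lemma 1.} {\it Let $Z(x)\ge1$ be the smallest number such that
\begin{equation}
|h(y,s)-h(x,0)|\le Z(x)\sqrt L\,(1+|y-x|/L)^\gamma
\quad\text{for all $y$ and all $s\le t$.}\label{env}
\end{equation}
Then $\Pr(Z(x)>a)\le C\exp(-ca^{2/(n+4)})$.}

{\it Proof.} Take $x=0$, a length $L'\ge L$ and a large $\lambda$. Put
\[
\ell=\lambda^{n+2}L',\qquad m=\lceil\lambda\sqrt\ell\,\rceil,\qquad
d_k=\ell(k/m)^{1/\gamma}\quad(k\ge m).
\]
Apply (\ref{init}) on dyadic ranges of $k$. Since $\gamma>1/2$, with
probability at least $1-Ce^{-c\lambda}$ we have $h(\cdot,0)<k$ on
$[-2d_k,2d_k]$ for all $k\ge m$. Assume this event.

Call a level $k\ge m$ {\it lost} once one of its particles has reached
$[-\ell,\ell]$. Levels are lost in increasing order. For each remaining level,
let $X_k^+$ and $-X_k^-$ be its nearest particles to the right and left of the
origin, with $X_k^\pm=\infty$ if there are none. Set
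\[
V=\#\{\text{lost levels}\}+\sum_{k,\pm}\psi_k^\pm,\qquad
\psi_k^\pm=e^{(d_k-X_k^\pm)/\ell}.
\]
Then $V(0)\le2m$, and $h\le m+V$ on $(-\ell,\ell)$. Losing a level does not
increase $V$, because $d_k\ge\ell$. Annihilation can only increase $X_k^\pm$.
A reflection that pushes $X_k^\pm$ inward pushes $X_{k+1}^\pm$ outward
equally, and $\psi_{k+1}^\pm\ge\psi_k^\pm$ at contact. So only drift and noise
can increase $V$.

The height formed by the selected particles alone lies above $h$. By
(\ref{field}), the drift of $X_k^+$ is therefore at least
\[
\sum_{l\ne k}\operatorname{sgn}(k-l)F(|X_k^+-X_l^+|)-\sum_lF(X_l^-).
\]
Each $X_l^-$ either exceeds $d_l$ or has $\psi_l^-\ge1$. As $n>\gamma$, the
last sum is at most $C\ell^{-n}(m+V)$.

A pair $k<l$ at distance $r=X_l^+-X_k^+$ contributes
$(\psi_k^+-\psi_l^+)F(r)/\ell$ to the drift of $V$. This is at most
$C\psi_k^+\min(1,r/\ell)r^{-n}/\ell$, and it is positive only if
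\[
r>d_l-d_k\ge\ell\max\{j/m,(j/m)^{1/\gamma}\},\qquad j=l-k.
\]
Summing over $j$ gives at most $C\psi_k^+\sigma(m)\ell^{-n-1}$. The left side
of the origin is treated in the same way.

Hence, while $V\le20m$, the drift of $\log(m+V)$ is at most
$C[D\ell^{-2}+\sigma(m)\ell^{-n-1}]$. By (\ref{scale}) and the choice of
$\ell$, this is at most $C/(\lambda t)$. The martingale part has quadratic
variation at most $2Dt/\ell^2\le C/\lambda$. The exponential martingale
inequality shows that $V$ reaches $20m$ before time $t$ with probability at
most $e^{-c\lambda}$.

By charge symmetry, $|h|\le C\lambda^{(n+4)/2}\sqrt{L'}$ on
$[-L',L']\times[0,t]$, except with probability $Ce^{-c\lambda}$. Use this for
$L'=2^jL$, $j\ge0$, with $\lambda$ replaced by
$\lambda2^{j(2\gamma-1)/(n+4)}$, and sum over $j$. $\square$

All the lower bounds now follow. For $1\le r\le\Lambda/2$, $h(r,0)$ has
variance at least $r/2$ and fourth moment at most $Cr^2$, so
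$\av{|h(r,0)|}\ge c\sqrt r$. Therefore
\begin{equation}
r\rho(t)\ge\av{|h(r,t)-h(0,t)|}\ge c\sqrt r-C\sqrt L.
\end{equation}
Taking $r$ to be a large multiple of $L$ gives $\rho\ge cL^{-1/2}$. The
constant uses only $K\ge0$ and $F(r)\le Cr^{-n}$, so it is uniform as the core
shrinks. This bound already excludes both $\nu=1/(n+2)$ for $n>1$ and the law
$(t\log t)^{-1/3}$ at $n=1$ in the noiseless problem.

For the upper bounds we first need a rough estimate of local particle numbers.

{\bf Lemma 2.} {\it For $p\ge2$ and $s\le t$, the number of particles in a unit
interval has $p$th moment at most $C_pt^{C_p}$.}

{\it Proof.} For $a\ge1$, put $r_0=(at)^{1/(1-\gamma)}\ge L$ and
$Y=\sum_{i\in\mathbb Z}(1+x_i^2/r_0^2)^{-1}$. Stop when (\ref{env}) at $x=0$
first fails with $a$ in place of $Z$. Until then,
$|E_i|\le Ca(L+|x_i|)^\gamma\le C(r_0+|x_i|)/t$. Reflections do not change
$Y$, and annihilations lower it. It\^o's formula bounds the drift of $Y^p$ by
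$C_pY^p/t$, so $\av{Y^p;Z(0)\le a}\le C_pr_0^p$. Use this with $2p$, apply the
Cauchy--Schwarz inequality and Lemma 1, and sum over dyadic $a$. $\square$

Consequently, for any $\eta>0$, places where $Z>L^\eta$ contribute less than
any inverse power of $t$ to the local averages below. Also,
$Z(x)\asymp Z(y)$ when $|x-y|\le2L$.

Next we compare two solutions with heights $h\le\tilde h$. Take a bounded
component of $\tilde S_k=\{\tilde h\ge k\}$ that meets $S_k$. Join each of its
endpoints to the nearest point of $S_k$ inside it, and call the resulting
segments {\it links}. A link $\alpha$ joins an inner particle $x_\alpha$ of $h$
to an outer particle $\tilde x_\alpha=x_\alpha-q_\alpha u_\alpha$ of
$\tilde h$. They have the same level and charge, and $u_\alpha$ is the length
of the link. A point $x$ lies in at most $\tilde h(x)-h(x)$ links. By
(\ref{field}), the drift of $u_\alpha$ is $b_\alpha[K]$, where
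\[
b_\alpha[J]=(J*\tilde h)(\tilde x_\alpha)-(J*h)(x_\alpha).
\]

{\bf Lemma 3.} {\it Let $\phi\ge0$ be convex, nonincreasing and $C^1$.
Reflections and annihilations do not increase
$\Psi=\sum_\alpha\phi(u_\alpha)$. For every even continuous $J$ with
$0\le J\le K$,
\begin{equation}
\sum_\alpha\phi'(u_\alpha)b_\alpha[J]\le
2\sum_\alpha u_\alpha\phi'(u_\alpha)
\sum_{\beta:\,q_\beta\ne q_\alpha}J_{\alpha\beta},\label{link}
\end{equation}
where $J_{\alpha\beta}$ is the mean of $J$ between $x_\alpha-x_\beta$ and
$\tilde x_\alpha-\tilde x_\beta$.}

{\it Proof.} Consider touching positive neighbors of levels $k$ and $k+1$;
negative ones are symmetric. Suppose they belong to $h$. Reflection can shorten
only a link at level $k$. If that link exists, nesting of the level sets shows
that the particle of level $k+1$ is linked too, with its outer particle further
right. Suppose instead that they belong to $\tilde h$. Reflection can shorten
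only a link at level $k+1$. If it exists, the particle of level $k$ is linked
too, with its inner particle further left. In both cases a link that is no
longer is lengthened by the same amount. By convexity, $\Psi$ does not
increase.

At an annihilation, components only merge or vanish. Each new link thus
contains an old link of the same level and charge, and distinct new links
contain distinct old ones. Again $\Psi$ does not increase.

For (\ref{link}), fill the gaps of $S_k$ that lie within $\tilde S_k$, and
delete the components of $\tilde S_k$ that still miss $S_k$. This lowers every
$b_\alpha[J]$ and leaves only linked particles. Now move each $x_\beta$ to
$\tilde x_\beta$ at constant speed, and integrate the derivative of
$(J*h)(x_\alpha)$ along this motion. The result is
\[
b_\alpha[J]\ge\sum_\beta J_{\alpha\beta}(u_\beta-q_\alpha q_\beta u_\alpha)
=\sum_\beta J_{\alpha\beta}(u_\beta-u_\alpha)
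+2u_\alpha\sum_{q_\beta\ne q_\alpha}J_{\alpha\beta},
\]
with $\beta$ running over the whole line. Multiply by $\phi'(u_\alpha)\le0$
and sum. The first double sum is nonpositive, because $J_{\alpha\beta}$ is
symmetric and $\phi'$ is nondecreasing. $\square$

Between annihilations this proof uses only the order of particles within each
system. It therefore remains valid if the linked pairs are kept fixed and some
$u_\alpha$ become negative.

We can now bound the mixing of the two species. Write $\bar\rho=\rho(t/2)$ and
\[
{\cal M}=\sum_i\kappa_i,\qquad
\kappa_i=\sum_{j\in\mathbb Z:\,q_j\ne q_i}K(x_i-x_j).
\]

{\bf Lemma 4.} {\it We have}
\begin{equation}
\int_{t/2}^t\av{\cal M}\,ds\le C\Lambda\bar\rho\log t.\label{mix}
\end{equation}

{\it Proof.} Start a second system from the positions $x_i(0)-\epsilon q_i$.
Its initial configuration has the same law as the first. Its height, obtained
by following this displacement, satisfies $\tilde h\ge h$ and
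$\int_0^\Lambda(\tilde h-h)=\epsilon\Lambda$.

We use a monotone coupling, in the spirit of attractive particle
systems~\cite{Lig}. Drive each linked particle of the second system by its
partner's Brownian motion, and the others independently. Update the links at
each annihilation. Both systems then have the correct law, and the $u_\alpha$
have no noise term. For $\phi(u)=\min(u,0)^2$, Lemma 3 gives
$d\Psi\le C_\Lambda\Psi\,ds$. So the lengths stay nonnegative, and
$h\le\tilde h$ at all times. Since the two height increments have the same law,
\begin{equation}
\Big\langle\sum_\alpha u_\alpha\Big\rangle\le
\av{\int_0^\Lambda(\tilde h-h)\,dx}=\epsilon\Lambda
\quad\text{at every time.}\label{area}
\end{equation}

Let $\epsilon\to0$ with $t$ and $\Lambda$ fixed. With probability tending to
one, all initial gaps exceed $2\epsilon$, so every link starts with length
$\epsilon$. Lemma 3 with $\phi=\min(u-\epsilon,0)^2$ then keeps every length at
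least $\epsilon$. An unlinked particle of $h$ borders a gap of some $S_k$ that
lies wholly in $\tilde S_k$. At a fixed time these gaps have positive lengths
that do not depend on $\epsilon$. By (\ref{area}), all particles of $h$ are
therefore linked with probability tending to one, and all link lengths tend to
zero in probability.

For $U\ge2$, take $\phi(u)=\log(U\epsilon/u)-1+u/(U\epsilon)$ on
$[\epsilon,U\epsilon]$, and $\phi=0$ beyond. Then $\Psi\le N\log U$, and
$2u\phi'(u)\le-1$ for $\epsilon\le u\le U\epsilon/2$. Lemma 3 and bounded
convergence give
\[
\int_{t/2}^t\Big\langle\sum_{i:\,u_i\le U\epsilon/2}\kappa_i\Big\rangle ds
\le\Lambda\bar\rho\log U+o(1),
\]
where $u_i$ is the length of the link of particle $i$. By (\ref{area}), the
mean number of longer links is at most $2\Lambda/U$. Lemma 2 gives
$\av{\sum_i\kappa_i^2}\le C\Lambda t^C$. By the Cauchy--Schwarz inequality, the
omitted terms thus total at most $C\Lambda t^CU^{-1/2}$. Choose $U$ to be a
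large power of $t$ and use $\bar\rho\ge c/t$. $\square$

Put $R=\rho(t)\sqrt{L(t)}$, and let $\bar R$ be its value at time $t/2$. To
prove (\ref{long})--(\ref{marg}), it is enough to show for large $t$ that
\begin{equation}
R\le C+\bar R/2,\label{rec}
\end{equation}
since iteration then bounds $R$.

Consider first the long-range region, where $t=L^{n+1/2}$. Let $M_{\min}$ be
the number of minority particles in an interval of length $\ell$, with
$1\le\ell\le CL$. Summing over disjoint intervals gives
$\av{\cal M}\ge c\Lambda\ell^{-n-2}\av{M_{\min}}^2$. The number of particles in
an interval is $2M_{\min}$ plus the absolute value of its charge. By
(\ref{mix}), there is thus a time $s\in[3t/4,t]$ with
\begin{equation}
\rho(t)\le\rho(s)\le\frac{\av{|h(\ell,s)-h(0,s)|}}{\ell}
+C\Big(\frac{\ell^n\bar\rho\log t}{t}\Big)^{1/2}.\label{cell}
\end{equation}
With $\ell=L$, Lemma 1 gives $R\le C+C(\bar R\log t)^{1/2}$, and hence
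$R\le C\log t$. This argument also applies at $D>0$, $n=3/2$, and proves the
bound stated there.

To remove the logarithm we need the slope of $h$ on a shorter scale. We compare
$h$ with a translate of itself, as in two-point gradient estimates for nonlocal
equations~\cite{KNV}. Take $m=\lceil L^{1/2-\delta}\rceil$ and
$\ell=m\sqrt L$. In the long-range region we can fix $0<\delta<1/2$ so that
$Dt\le C\ell^2$. Apply Lemma 3 to $\tilde h=h+m$ with $\phi(u)=e^{-u/\ell}$.
Each link now joins two particles of the same system, so noise adds the drift
$2D\Psi/\ell^2$.

Let $J\le K$ be a smooth even bump of width $\omega L$ and height
$c(\omega L)^{-n-1}$, with $\omega$ small and fixed. By (\ref{link}), the
kernel $K-J$ does not increase $\Psi$. For $J$ we have directly
\[
b_\alpha[J]\ge m\int J-\int_{{\rm link}\ \alpha}|J'*h|\,dx,\qquad
\av{|J'*h|}\le C_\omega L^{-n-1/2},
\]
where the second bound is from Lemma 1. At most $m$ links cover any point, so
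\begin{equation}
d\av\Psi\le\Big[-\frac{c\omega^{-n}-C}{t}\av\Psi
+\frac{C_\omega\Lambda}{t\sqrt L}\Big]ds.
\end{equation}
We have $\Psi\le N$ at time $t/2$. The number of links is at most
$e\Psi+m\Lambda/\ell$, because their total length is at most $m\Lambda$. Given
$\eta>0$, we can therefore choose $\omega$ so that the mean density of links is
at most $\eta\bar\rho+C_\eta L^{-1/2}$ throughout $[3t/4,t]$.

If $h(\ell)-h(0)>m$, each level $k$ with $h(0)+m<k\le h(\ell)$ has a link
inside $[0,\ell]$. A drop in height is symmetric. Hence the first term on the
right of (\ref{cell}) is at most $\eta\bar\rho+C_\eta L^{-1/2}$. We obtain
\[
R\le C_\eta+C\eta\bar R+C(L^{-\delta n}\bar R\log t)^{1/2}.
\]
For small $\eta$ this gives (\ref{rec}), and (\ref{long}) is proved.

In the remaining regions, where $n>3/2$, domains are emptied by thermal or
mechanical pressure. Let $g$ be $h(\cdot,0)$ averaged with a smooth bump of
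width $L$. By Lemma 1,
\[
|h-g|\le CZL^{1/2},\qquad |g'|\le CZL^{-1/2},\qquad |g''|\le CZL^{-3/2}.
\]
We use the functional ${\cal E}=\int_0^\Lambda H(h-g)\,dx$ and a cutoff length
$w$, chosen as follows:
\[
\begin{array}{lll}
H(v)=v^2/2,&\quad w=L^{1-\delta},&\quad\text{if }D>0;\\
H(v)=\sqrt{L^2+Lv^2},&\quad w=L/\log t,&\quad\text{if }D=0.
\end{array}
\]
Here $0<\delta<1-3/(2n)$. Put $a(v)=H(v+\frac12)-H(v-\frac12)$ and
$a_i=a(h_i-g(x_i))$. Then $\partial{\cal E}/\partial x_i=-q_ia_i$, and
$\cal E$ is continuous at annihilations.

If $D=0$, a gap between like neighbors opens at speed $2F(0)>0$ at contact, so
no reflection occurs. If $D>0$, reflections contribute $-\sum_id\xi_i$ to
$d{\cal E}$. The It\^o term is then
$D\sum_iq_ig'(x_i)=D\int[g'^2-(h-g)g'']$, whose mean is at most $C\Lambda/L$.
Since $0\le\av{\cal E}\le C\Lambda L$, both cases give
\begin{equation}
\av{\int_{t/2}^t\sum_i(a_iE_i\,ds+d\xi_i)}\le C\Lambda L.\label{virial}
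\end{equation}

Split (\ref{field}) at $|y-x_i|=w$ into near and far parts. The near part is
the field of the force $F_w=\max(F-F(w),0)$, so
\[
\sum_ia_iE_i^{\rm near}=\sum_{i<j}(q_ia_j-q_ja_i)F_w(x_j-x_i).
\]
Call a pair $i<j$ {\it regular} if $q_i=q_j$ and none of $i,\dots,j-1$ has the
level of $j$. Then $k=q_i(h_j-h_i)\ge1$, and each $k$ occurs at most once for a
given $i$. In a like pair that is not regular, replace $j$ by the preceding
particle of its level. This maps such pairs injectively to opposite pairs that
are no further apart. As $F(r)\le C(1+r)K(r)$,
\begin{equation}
\sum_{\text{pairs not regular}}F_w\le Cw{\cal M}.\label{irr}
\end{equation}

For a regular pair at distance $r\le w$, let $\theta=CZ(x_i)/\sqrt L$ bound
$|g'|$. The mean value theorem gives
\[
q_i(a_j-a_i)\ge c\mu_ik-C\theta r\,{\bf 1}_{\{\theta r>k/2\}},
\]
where $\mu_i=1$ if $D>0$ and $\mu_i=Z(x_i)^{-3}$ if $D=0$. After multiplication
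by $F_w(r)$, the negative terms belonging to a given $i$ total at most
\begin{equation}
C\theta^n\sum_{k\le2\theta L}k^{1-n}\le CZ(x_i)^C\,\Pi,\qquad
\Pi=L^{1/2-n}\sigma(\sqrt L).\label{err}
\end{equation}

Suppose that $D>0$, so $t=L^2$. We have $|a_i|\le CZ\sqrt L$ and
$|E_i^{\rm far}|\le CZ\sqrt L\,w^{-n}$. As noted after Lemma 2, any fixed power
of $Z$ may be replaced by $L^\eta$. Combining (\ref{mix}) and
(\ref{virial})--(\ref{err}), we find
\begin{align}
{\cal A}&\equiv\frac1\Lambda
\av{\int_{t/2}^t\Big(\sum_{i<j}F_w\,ds+\sum_id\xi_i\Big)}\nonumber\\
&\le CL+CL^\eta\bar\rho\,\big(w\sqrt L\log t+t\Pi+tLw^{-n}\big)
\le CL(1+\bar R).\label{imp}
\end{align}
The last step holds for small $\eta$, because each of the three terms in
parentheses is smaller than $L^{3/2}$ by a power of $L$.

Thermal motion supplies a lower bound on $\cal A$. Let $r_i=x_{i+1}-x_i$, keep
$\rho=\rho(t)$ fixed, and apply It\^o's formula on $[t/2,t]$ to
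$\rho^{-1}\sum_ie^{-\rho r_i}$. Its endpoint values and jumps contribute at
most $C\Lambda\bar\rho/\rho$ in the mean. Forces and reflections contribute at
most $\sum_i(|E_i|\,ds+2\,d\xi_i)$ in absolute value. The It\^o term is
$2D\rho\sum_ie^{-\rho r_i}$. Jensen's inequality, used first for the gaps and
then for $N$, gives
\[
\Big\langle\sum_ie^{-\rho r_i}\Big\rangle
\ge\av{Ne^{-\rho\Lambda/N}}\ge\Lambda\rho/e.
\]
Therefore
\begin{equation}
cDt\rho^2\le C\bar\rho/\rho+2{\cal A}+CL^{\eta+1/2}t\bar\rho w^{-n}
\le CL(1+\bar R).
\end{equation}
Thus $R^2\le C(1+\bar R)$, which implies (\ref{rec}) and proves (\ref{diff}).

Suppose now that $D=0$ and $n\ge2$. Here
\[
|a_i|\le\sqrt L,\qquad t\Pi\asymp L^{3/2},\qquad w^{1-n}\le C\Pi.
\]
Divide the ring into equal cells of length between $w/4$ and $w/2$. To a cell
with $M$ particles, and to each particle in it, assign the scaled density
$P=\sqrt L\min(1,M/w)$.

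Let $k_0=\lfloor L^{1/6}\rfloor$. If $P\ge1$, then $M\ge2k_0$ for large $t$.
For each $k\le k_0$, the cell then contains at least $M/2$ pairs $(i,i+k)$,
with mean distance at most $kw/M$. Within a cell $F_w\ge cF$, so Jensen's
inequality gives
\begin{equation}
\sum_{k\le k_0}k\sum_{i,\,i+k\,\in\,{\rm cell}}F_w(x_{i+k}-x_i)
\ge cM\Big(\frac{P}{\sqrt L}\Big)^n\sum_{k\le k_0}k^{1-n}
\ge cM\Pi P^n.\label{gain}
\end{equation}
At $n=2$ the harmonic sum produces the logarithm in (\ref{marg}). If
$i,\dots,i+k$ all have the same charge, the pair is regular with level
difference $k$. Every other pair in (\ref{gain}) encloses two opposite
neighbors. Over all cells, those pairs contribute at most
$Ck_0^3w{\cal M}\le C\sqrt L\,w{\cal M}$.

For the far field, distances above $L$ contribute at most $CZL^{1/2-n}$. At
smaller distances, $|h(y)-h_i|$ is bounded both by $CZ\sqrt L$ and by the
number of particles in the cells from $x_i$ to $y$. It is hence at most
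$CZwL^{-1/2}$ times the sum of $P$ over those cells. A cell $j$ steps away,
with data $M'$ and $P'$, thus contributes at most $CZw^{1-n}(1+j)^{-n}P'$ to
$|a_iE_i^{\rm far}|$. Since $P$ is nondecreasing in $M$, we have
$MP'\le MP+M'P'$. Summing over cells gives
\begin{equation}
\sum_i|a_iE_i^{\rm far}|\le C\Pi\sum_iZ(x_i)(P_i+1).\label{far}
\end{equation}

Equations (\ref{irr}), (\ref{err}), (\ref{gain}) and (\ref{far}) give, with
$Z=Z(x_i)$,
\begin{equation}
\sum_ia_iE_i+C\sqrt L\,w{\cal M}
\ge\Pi\sum_i\big(cZ^{-3}P_i^n-CZP_i-CZ^C\big)
\ge\Pi\sum_i\big(P_i-CZ^C\big).\label{last}
\end{equation}
Cells with $P<1$ are covered by the term $CZ^C$, and the second step is Young's
inequality.

Fix a large constant $A$. Each summand on the right of (\ref{last}) is at least
$A$, except in cells with $P<A+CZ^C$. Such a cell holds at most
$(A+CZ^C)w/\sqrt L$ particles, unless $A+CZ^C>\sqrt L$, which is negligible by
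Lemmas 1 and 2. The last sum therefore has mean at least
$\Lambda(A\rho(t)-C_AL^{-1/2})$. Integrate (\ref{last}) over time and use
(\ref{virial}), (\ref{mix}) and $w\log t=L$. This gives $AR\le C_A+C\bar R$,
with $C$ independent of $A$. So (\ref{rec}) holds, and (\ref{press}) and
(\ref{marg}) are proved.

It remains to treat $0<n<1/2$. Now $t$ is fixed, constants may depend on it,
and $\Lambda\to\infty$. Put
\[
E_*=\Lambda^{1/2-n},\qquad \ell=E_*\log^2\Lambda,\qquad
b=\sqrt\ell\,\log\Lambda.
\]
By (\ref{init}), with probability tending to one,
$|h(x,0)-h(y,0)|\le C(1+|x-y|)^{1/2}\log\Lambda$ for all $x,y$. Using also
periodicity, the initial field $\int K(y-x)[h(x,0)-h(y,0)]\,dy$ is then
$O(E_*\log\Lambda)$. It varies by $O(b)$ over distances $\ell$. Let $G$ be its
smooth average on the scale $\ell$.

As long as no particle has moved further than $\ell$, the height has changed by
$O(b)$. Both $E_i$ and $G(x_i)$ then equal $E_i(0)+O(b)$. This lasts until time
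$t$ with probability tending to one. Indeed, $\sum_i\cosh[x_i(s)-x_i(0)]$
starts at $\Lambda$, is not increased by reflections or annihilations, and has
relative drift $O(E_*\log\Lambda)=o(\ell)$.

The drift of $\int_0^\Lambda Gh\,dx$ is
$-\sum_i[G(x_i)E_i+Dq_iG'(x_i)]$, and its reflection terms cancel. Its total
change is $O(\Lambda\ell b)$, and its martingale part is $O(\ell\sqrt\Lambda)$
in probability. Hence
\begin{equation}
\sum_{i\ \text{alive at}\ t}E_i(0)^2=O(\Lambda\ell b)=o(\Lambda E_*^2).
\label{fast}
\end{equation}
The initial field on a given particle is a sum of independent, centered,
uniformly bounded terms. Its variance is at least $cE_*^2$, because the
periodized force is at least $F(r)-F(\Lambda-r)\ge c\Lambda^{-n}$ for
$0<r<\Lambda/4$. By the Berry--Esseen theorem,
$\Pr(|E_i(0)|\le\eta E_*)\le C\eta+o(1)$. With (\ref{fast}), this gives
$\rho(t)\le C\eta+o(1)$ for every $\eta>0$, and completes the proof of the
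theorem.

We have thus shown that in one dimension the intermediate law of
Refs.~\cite{GRC,BGC} holds for the particle system itself when $1/2<n<3/2$, and
that it fails for $0<n<1/2$. Without diffusion it extends to $n=2$, acquires a
logarithm there, and gives way to the exponent implied by Ref.~\cite{R}. The
proof also identifies $L(t)$ in (\ref{long})--(\ref{marg}) as the scale below
which the initial state is forgotten. An interval of length $r\gg L$ keeps its
initial charge, of order $\sqrt r$, up to an error $O(\sqrt L)$. For $r\ll L$,
its mean absolute charge has fallen to at most $Cr/\sqrt L\ll\sqrt r$.

Several questions remain. We expect that the factor $\log t$ at $D>0$, $n=3/2$
can be removed. The cases $n=0$ and $n=1/2$, upper bounds for a force without a
core, and the limiting amplitudes are not treated here. For $d\ge2$ there is no
ordered height function, and the phase diagram of Refs.~\cite{GRC,BGC,R} is
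still a conjecture.

\end{document}
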